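\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\mx}{\mu_{\max}}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\sHom}{\mathcal{H}om}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Soc}{Soc}
\DeclareMathOperator{\rk}{rank}

\newtheorem{lema}{Lemma}[section]
\newtheorem{cor}[lema]{Corollary}
\newtheorem{teo}[lema]{Theorem}
\newtheorem{prop}[lema]{Proposition}
\newtheorem{mthm}{Theorem}
\newtheorem{mcor}[mthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[lema]{Definition}
\newtheorem{exe}[lema]{Example}

\begin{document}

\title{On the Hyperplane Sections of Stable Sheaves of Small Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

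\begin{abstract}
We prove that a stable reflexive sheaf of rank less than $n$ on a smooth
projective $n$-fold stays stable on a general hyperplane section, unless it is
a twist of a null-correlation bundle, of the relative tangent or cotangent
bundle of a scroll over a curve, or of the spinor bundle on a quadric of
dimension $3$ or $5$. On $\PP^n$ we go up to rank $2n-6$, and show that every
exception is caused by a morphism from the cotangent bundle. This extends the
restriction theorems of Barth and of Ein, Hartshorne and Vogelaar, which
concern ranks two and three, to higher rank.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines which stable sheaves of small rank cease to be stable on
a general hyperplane section. We work over $\CC$, and stability always means
slope stability.

The subject begins with W. Barth's theorem \cite{Ba}: a stable bundle of rank
two on $\PP^n$, $n\ge3$, has stable restriction to a general hyperplane, unless
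it is a twisted null-correlation bundle on $\PP^3$. Rank three was treated by
M. Schneider \cite{Sc}, H. Spindler \cite{Sp}, and L. Ein, R. Hartshorne and
H. Vogelaar \cite{EHV}. The case which they left undecided on $\PP^3$ was
settled recently by I. Coand\u a \cite{Co2}. For rank two on the quadric
threefold the only exception is the spinor bundle, by L. Ein and I. Sols
\cite{ES} as corrected by I. Coand\u a and D. Faenzi \cite{CF}.

For semistability there is a uniform answer. M. Maruyama \cite{Ma} proved that
it is preserved on any smooth variety as long as the rank is less than the
dimension. The general theorems on stability, such as those in \cite{MR} and
\cite{BK}, need hypersurfaces of large degree. To our knowledge, the problem of
extending Barth's theorem to all ranks in Maruyama's range has remained open,
even on $\PP^n$. Our first result solves it on every smooth variety. By a
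\emph{scroll} we mean a projective bundle $X\to B$ over a smooth curve, embedded
with linear fibres.

\begin{mthm}\label{T1}
Let $X\subset\PP^N$ be a smooth projective variety of dimension $n\ge3$, and
let $E$ be a stable reflexive sheaf of rank $r<n$ on $X$. Then the restriction
of $E$ to a general hyperplane section is stable, unless $r=n-1$ and, up to
twist by a line bundle, one of the following holds:
\begin{itemize}
\item[(i)] $X=\PP^n$ is linear, $n$ is odd, and $E$ is a null-correlation bundle;
\item[(ii)] $X\to B$ is a scroll, and $E$ is $T_{X/B}$ or $\Omega^1_{X/B}$;
\item[(iii)] $X$ is a quadric of dimension $3$ or $5$, and $E$ is the spinor bundle.
\end{itemize}
Conversely, all these bundles are stable and their general restrictions are not.
\end{mthm}

The second part of the paper concerns projective space, where the range of
ranks can be almost doubled.

\begin{mthm}\label{T2}
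Let $E$ be a stable reflexive sheaf on $\PP^n$ of rank $2\le r\le 2n-6$. The
following are equivalent:
\begin{itemize}
\item[(i)] the restriction of $E$ to a general hyperplane is not stable;
\item[(ii)] some twist $E'$ of $E$ or of $E^*$ has $c_1(E')\in\{0,-1\}$ and
admits a nonzero morphism $\Omega^1_{\PP^n}(1)\to E'$.
\end{itemize}
\end{mthm}

In rank $n$ this gives the analogue of the infinite family of exceptions found
on $\PP^3$ in \cite{EHV}.

\begin{mcor}\label{C3}
Let $E$ be a stable reflexive sheaf of rank $n$ on $\PP^n$, $n\ge6$. Its
restriction to a general hyperplane fails to be stable if and only if some
twist $E'$ of $E$ or of $E^*$ either is $\Omega^1_{\PP^n}(1)$, or fits in an
exact sequence
$$0\lra\Omega^1_{\PP^n}(1)\lra E'\lra\OO_{H_0}(-c)\lra0$$
with $H_0$ a hyperplane and $c\ge1$.
\end{mcor}

The bound $2n-6$ cannot be replaced by $2n-5$, because of a bundle of rank $5$
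on $\PP^5$. For every $n\ge4$ the equivalence fails in rank $2n-3$. Both
examples are in Section \ref{examples}. We do not classify the exceptions of
rank greater than $2n-6$ which are not covered by Theorem \ref{T1}.

Our strategy is to restrict to a whole flag of linear sections. A destabilizing
subsheaf which does not come from $X$ has to grow at each step, and this costs
rank. The growth is detected by the socle of the module $H^1_*$, whose elements
of degree $-1$ are morphisms from the cotangent bundle. Two tools are borrowed.
One is the standard descent argument of Grauert--M\"ulich type, along with
Maruyama's induction. The other is the socle lemma of R. Strano \cite{St} and
C. Huneke and B. Ulrich \cite{HU}, of which we need a refinement. Strano's
method was applied to restrictions of bundles in \cite{Co1}, and the role of
$\Omega^1(1)$ on $\PP^3$ is visible in \cite{EHV,Co2}.

\section{Preliminaries}

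\subsection{Linear sections}

From now on $X\subset\PP^N$ is smooth and nondegenerate, of dimension $n\ge2$,
and $V=H^0(\OO_{\PP^N}(1))$. A subspace $U\subset V$ cuts out a linear section
$X_U$. We write $X_j$ for a general section of codimension $j$, and put $D=X_1$
and $C=X_{n-1}$. Restriction is denoted by a subscript. ``General'' may be read
as ``very general'', since stability is an open condition. Degrees and slopes
are taken with respect to $\OO(1)$, so they do not change under restriction.

Reflexive sheaves restrict to reflexive sheaves on $X_j$, compatibly with
$\sHom$. A reflexive sheaf $G$ on $X$ has $H^1(G(t))=0$ for $t\ll0$. If
$\mx(G)\le0$, then $H^0(G(-1))=0$ and $H^0(G)\otimes\OO\to G$ is injective. By
the Lefschetz theorems, $\Pic X\to\Pic D$ is bijective for $n\ge4$, is
injective for $n=3$, and has countable kernel for $n=2$.

Let $M=M_X=\Omega^1_{\PP^N}(1)|_X$, so that
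\begin{equation}\label{euler}
0\lra M\lra V\otimes\OO_X\lra\OO_X(1)\lra0 .
\end{equation}
The fibre $M_x$ is the space of linear forms vanishing at $x$, and
$M|_{X_U}\simeq (U\otimes\OO)\oplus M_{X_U}$. Hence a morphism $M\to G$ induces
a map $U\to H^0(G_{X_U})$. In particular a nonzero morphism to a torsion free
$G$ gives a nonzero section of $G_D$. On $\PP^n$ the bundle $M$ is stable of
slope $-1/n$.

The incidence variety $I=\{(x,[\ell]):\ell(x)=0\}$ has projections $q:I\to X$
and $p:I\to\PP(V)$. The first is a projective bundle, so
$\Pic I=q^*\Pic X\oplus\mathbb Z\,p^*\OO(1)$.

We also use the following classical fact.
\begin{itemize}
\item[($*$)] If two general members of an irreducible family of $k$-dimensional
linear spaces meet in dimension at least $k-1$, then all members contain a
fixed space of dimension $k-1$, or all lie in a fixed space of dimension $k+1$.
\end{itemize}

\subsection{Descent and Maruyama's theorem}

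A subsheaf of $G_{X_U}$ which is defined intrinsically, such as the maximal
destabilizing subsheaf, is Galois invariant at the generic point of the
Grassmannian. It therefore varies algebraically with the general $U$.

\begin{lema}\label{descent}
Let $G$ be reflexive and $1\le j\le n-2$. Let $S(U)\subset G_{X_U}$ be an
algebraic family of saturated subsheaves, for general $U$ of dimension $j$.
Suppose that, for general $U'$ of dimension $j+1$, the general $U\subset U'$
give only finitely many subsheaves $S(U)|_{X_{U'}}$. Then there is a saturated
subsheaf $G'\subset G$ with $G'_{X_U}=S(U)$.
\end{lema}

\begin{proof}
For general $x$, the map $U\mapsto S(U)_x\subset G_x$ is a rational map on the
Grassmannian of $j$-dimensional subspaces of $M_x$. It is constant along the
general line of this Grassmannian, so it is constant. We get a rational section
of a Grassmann bundle of $G$, which defines $G'$.
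\end{proof}

\begin{teo}[Maruyama \cite{Ma}]\label{maruyama}
If $G$ is semistable of rank less than $n$, then $G_D$ is semistable.
\end{teo}

We recall the argument. We may take $G$ reflexive and $n\ge3$. If $G_D$ is not
semistable, its Harder--Narasimhan factors have rank less than $n-1$, so by
induction they stay semistable on $X_2$. Then the maximal destabilizing
subsheaf of $G_D$ restricts to that of $G_{X_2}$, and it descends to $X$ by
Lemma \ref{descent}, which is absurd.

\subsection{The socle lemma}

Part (i) below is the lemma of \cite{St,HU}. Part (ii) is the refinement we need.

\begin{lema}\label{socle}
Let $A$ be a graded $\mathrm{Sym}\,V$-module with finite dimensional pieces and
with $A_t=0$ for $t\ll0$. Let $\ell\in V$ be general and $\bar A=A/\ell A$.
\begin{itemize}
\item[(i)] If the socle of $\bar A$ is zero in degrees $\le t_0$, then $\ell$ is
injective on $A_t$ for all $t\le t_0$.
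\item[(ii)] Suppose that no nonzero element of $\bar A$ of degree $\le-2$ is
killed by a hyperplane of $V/\CC\ell$, and that the socle of $\bar A$ has
dimension at most $1$ in degree $-1$. Then the kernel of $\ell$ on $A_{-1}$ has
dimension at most $1$.
\end{itemize}
\end{lema}

\begin{proof}
Fix $t$ such that $\ell$ is injective in degrees less than $t$. For $i\ge0$ let
$K_i$ be the kernel of $\ell^{i+1}:A_{t-i}\to A_{t+1}$, let $\bar K_i$ be its
image in $\bar A$, and put $K_{-1}=0$. Multiplication by $\ell$ maps $K_{i+1}$
isomorphically onto $K_i\cap\ell A$. Hence $\dim K_0=\sum_i\dim\bar K_i$.

As $\ell$ is general, any $\beta\in K_i$ extends to a holomorphic function of
$\ell$ with $\ell^{i+1}\beta(\ell)=0$. Differentiating in a direction $v\in V$
gives
$$\ell^i\big((i+1)v\beta+\ell\,\partial_v\beta\big)=0 .$$
Therefore $V\cdot\bar K_i\subset\bar K_{i-1}$.

For (i), let $t$ be the least degree in which $\ell$ is not injective. The
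first nonzero $\bar K_i$ lies in the socle, so $t>t_0$. For (ii), part (i)
allows us to take $t=-1$. Then $\bar K_0$ lies in the socle and has dimension
at most $1$. So each element of $\bar K_1$ is killed by a hyperplane, and
$\bar K_1=0$. Inductively $\bar K_i=0$ for all $i\ge1$.
\end{proof}

\begin{lema}\label{koszul}
Let $G$ be reflexive and $t\le-2$. Let $\beta\in H^1(G(t))$ be killed by a
subspace $V'\subset V$ whose base locus has codimension at least $2$ in $X$.
If $H^0(G)=0$, or if $\mx(G)\le0$ and $\dim V'\ge3$, then $\beta=0$.
\end{lema}

\begin{proof}
Let $0\to G(t)\to\tilde G\to\OO\to0$ be the extension given by $\beta$. Each
$x\in V'$ lifts to a section $\tilde x$ of $\tilde G(1)$, and
$s_{xy}=x\tilde y-y\tilde x$ is a section of $G(t+2)$. These sections vanish.
This is clear if $H^0(G(t+2))=0$. Otherwise $t=-2$, and it follows from the
relation $xs_{yz}+ys_{zx}+zs_{xy}=0$ for independent $x,y,z$, because
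$H^0(G)\otimes\OO\to G$ is injective. So $\tilde x/x$ does not depend on $x$.
It is a section of the reflexive sheaf $\tilde G$ outside codimension $2$,
hence everywhere, and it splits the extension.
\end{proof}

\subsection{Inert sheaves}

For a reflexive sheaf $G$, let $\Soc_t(G)\subset H^1(G(t))$ be the subspace
killed by $V$. By \eqref{euler},
$$\Soc_{-1}(G)\simeq\mathrm{coker}\big(\Hom(V\otimes\OO,G)\to\Hom(M,G)\big).$$

\begin{defi}
The sheaf $G$ is \emph{inert} if $\Soc_t(G)=0$ for all $t<0$.
\end{defi}

By Lemma \ref{koszul}, a sheaf with $\mx(G)\le0$ is inert if and only if every
morphism $M\to G$ extends to $V\otimes\OO$. Trivial bundles are inert by Kodaira
vanishing.

\begin{prop}\label{lift}
Let $G$ be reflexive.
\begin{itemize}
\item[(i)] If $H^0(G_D(-1))=0$ and $H^0(G)\to H^0(G_D)$ is onto, then $G$ is inert.
\item[(ii)] If $G_{X_j}$ is inert for some $1\le j\le n-2$, then
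$H^0(G)\to H^0(G_{X_j})$ is onto.
\end{itemize}
\end{prop}

\begin{proof}
Put $A=H^1_*(G)$, and let $\ell$ be the equation of $D$. The kernel of $\ell$ on
$A_t$ is the cokernel of $H^0(G(t+1))\to H^0(G_D(t+1))$. This gives (i).
Moreover $A/\ell A\subset H^1_*(G_D)$. So if $G_D$ is inert, Lemma
\ref{socle}(i) shows that $\ell$ is injective on $A_t$ for $t<0$. Then the
sections of $G_D$ lift and $G$ is inert. Part (ii) follows by induction on $j$.
\end{proof}

\subsection{The exceptional bundles}

A null-correlation bundle on $\PP^n$, $n$ odd, is the cokernel $\NN$ of the map
$\OO(-1)\to M$ given by a symplectic form. It is stable and self-dual of degree
$0$. The module $H^1_*(\NN)$ is $\CC$, placed in degree $-1$, and
$H^2(\NN(-2))=0$.

On a scroll $\pi:X\to B$ the bundle $\mathcal E=\pi_*\OO(1)$ is ample, and there
is an exact sequence
\begin{equation}\label{releuler}
0\lra\OO(-1)\lra\pi^*\mathcal E^*\lra T_{X/B}(-1)\lra0 .
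\end{equation}
The natural surjection $M\to\Omega^1_{X/B}(1)$ trivializes $\Omega^1_{X/B}(1)$
on $C$. So this bundle is semistable of degree $0$.

Spinor bundles are stable and have no intermediate cohomology. On an odd
dimensional quadric the spinor bundle is self-dual up to twist, and it restricts
to the sum of the two spinor bundles of $D$; see \cite{Ot}. On the quadric
surface these are $\OO(-1,0)$ and $\OO(0,-1)$.

\begin{lema}\label{quadric}
Let $X$ be a quadric, and let $E$ be stable and reflexive of rank at least $2$.
If $E_{X_j}$ is a sum of twisted spinor bundles for some $1\le j\le n-2$, then
$E$ is a twisted spinor bundle.
\end{lema}

\begin{proof}
If $H^1_*(G_D)=0$ for a reflexive $G$, then $H^1_*(G)=0$, and so
$H^0_*(G)/\ell H^0_*(G)=H^0_*(G_D)$. Going up the flag, we see that $H^0_*(E)$
is a maximal Cohen--Macaulay module. By Kn\"orrer's theorem \cite{Kn}, $E$ is a
sum of line bundles and twisted spinor bundles.
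\end{proof}

\section{Morphisms from the cotangent bundle}

We first show that each element of the socle uses up about $n$ units of rank.

\begin{prop}\label{rank}
Let $G$ be a reflexive sheaf on $\PP^n$ with $\mx(G)\le0$, and let
$\sigma\in\{1,2\}$. If $\dim\Soc_{-1}(G)\ge\sigma$, then
$$\rk G\ge h^0(G)+\sigma(n-2)+1 .$$
\end{prop}

\begin{proof}
A subspace of $\Soc_{-1}(G)$ of dimension $\sigma$ defines an extension
$$0\lra G\lra\tilde G\lra\OO(1)^{\oplus\sigma}\lra0$$
with $H^0(\tilde G(-1))=0$ and $h^0(\tilde G)=h^0(G)+\sigma(n+1)$. Let
$G'\subset\tilde G$ be the reflexive hull of the subsheaf generated by the
global sections. Its degree is at most $\sigma$. On a general line $L$ it is a
sum of line bundles of nonnegative degrees.

We claim that $H^0(G'_L(-2))=0$. Otherwise $G'_L$ is the sum of $\OO(2)$ and a
trivial bundle. The maximal destabilizing subsheaf $F\subset G'$ has positive
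degree, so $F_L$ is the sum of $\OO(2)$ and line bundles of degree $\le0$. The
splitting type of a semistable sheaf has no gap greater than $1$, by the
Grauert--M\"ulich--Spindler theorem \cite[Thm 3.1.2]{HL}. Hence $F=\OO(2)$,
which contradicts $H^0(\tilde G(-1))=0$.

Let $b_i=h^0(G'_{\PP^i}(-1))$ along a general flag. Then $b_1\le\sigma$ and
$b_n=0$. By the claim, $H^0(G'_{\PP^i}(-2))=0$ for all $i$, so $b_{i+1}\le b_i$.
If $b_{i+1}=b_i$, Proposition \ref{lift} shows that the sections of
$G'_{\PP^{i+1}}(-1)$ lift to $\PP^n$, so $b_{i+1}=0$. It follows that
$b_2+\dots+b_n\le\sigma-1$. Therefore
$$h^0(G)+\sigma(n+1)=h^0(G')\le h^0(G'_L)+b_2+\dots+b_n\le
(\rk G+\sigma)+\sigma+(\sigma-1). \qedhere$$
\end{proof}

\begin{cor}\label{kernel}
Let $G$ be a reflexive sheaf on $\PP^n$ with $\mx(G)\le0$. If $\psi:M\to G$ does
not extend to $V\otimes\OO$, then $\ker\psi$ is $0$ or $\OO(-1)$.
\end{cor}

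\begin{proof}
Apply Proposition \ref{rank} to the saturation of the image, which therefore has
rank at least $n-1$. A nonzero kernel is thus $\OO(-b)$ with $b\ge1$, and then
the image has degree $b-1\le0$.
\end{proof}

The next result produces a morphism from $M$ on $X$ itself.

\begin{prop}\label{linear}
Let $n\ge3$, and let $E$ be a stable reflexive sheaf of rank at least $2$ with
$\mx(E_D)=0$ and $w:=h^0(E_D)\ge1$. If $h^0(E_{X_2})\le w+1$ and $E_{X_2}$ is not
trivial, then $\Hom(M,E)\ne0$.
\end{prop}

\begin{proof}
Note that $\mu(E)\le0$. Let $W_\ell$ be the space of sections of $E$ on the
hyperplane section $\ell=0$. For general $x$ and general $\ell\in M_x$, their
values form a subspace $W_\ell(x)\subset E_x$ of dimension $w$. For general
$\ell,\ell'\in M_x$, both $W_\ell$ and $W_{\ell'}$ embed in $H^0(E_{X_2})$, where
$X_2=\{\ell=\ell'=0\}$. So $W_\ell(x)$ and $W_{\ell'}(x)$ meet in dimension at
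least $w-1$.

Let $E_1\subset E$ be the saturated subsheaf whose general fibre is the span of
all the $W_\ell(x)$. Suppose that $\rk E_1\le w+1$. Then $E_1|_{X_2}$ is
generically generated by $W_\ell+W_{\ell'}$, so $\deg E_1\ge0$, and $E_1=E$ by
stability. Thus $E_{X_2}$ is generically generated of degree $\le0$, hence
trivial, which is excluded. So $\rk E_1\ge w+2$.

By ($*$), the intersection of the $W_\ell(x)$ defines a saturated subsheaf
$E_0\subset E$ of rank $w-1$. Its restriction to $X_2$ is generically generated
by $W_\ell\cap W_{\ell'}$, so $\deg E_0\ge0$. By stability $E_0=0$, that is,
$w=1$.

The sections now define a saturated subsheaf of rank one of $q^*E$. It is a line
bundle, trivial on $D$, hence of the form $p^*\OO(-a)$. For general $x$ it gives
a rational map $g:\PP(M_x)\dashrightarrow\PP(E_x)$, defined by forms of degree
$a$ without common factor. The image of $g$ is not contained in a line, as
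$\rk E_1\ge3$. On the other hand $g$ maps a general line onto a line, with
degree $a$.

Suppose that $a\ge2$. Then a general line through a general point meets the
fibre of $g$ through that point a second time, outside the base locus. So the
general fibre has codimension one, and the image of $g$ is a curve. This curve
is the image of a general line, a contradiction. Hence $a=1$, and
$\Hom(M,E)=H^0(I,q^*E\otimes p^*\OO(1))\neq0$.
\end{proof}

Finally, we classify the morphisms which occur in rank $n-1$.

\begin{prop}\label{classify}
Let $E$ be reflexive of rank $n-1$, and let $\varphi:M\to E$ be such that
$U\otimes\OO\to E_{X_U}$ is an isomorphism for general $U$ of dimension $n-1$.
Then one of the following holds:
\begin{itemize}
\item[(i)] $E$ is trivial and $\varphi$ extends to $V\otimes\OO$;
\item[(ii)] $X=\PP^n$ and $E\simeq(M/\OO(-1))^{**}$;
\item[(iii)] $X\to B$ is a scroll and $\varphi$ is the natural surjection onto
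$\Omega^1_{X/B}(1)$.
\end{itemize}
\end{prop}

\begin{proof}
Put $K=\ker\varphi$ and $L=\det E$. Then $\deg L=0$. Since $\varphi$ is onto in
codimension one, $E=(M/K)^{**}$. For general $x$, the forms in $K_x$ cut out a
linear space $\Pi_x\simeq\PP^{n-1}$ through $x$.

\emph{Step 1. If two general $\Pi_x$ meet in dimension at least $n-2$, then}
(i) \emph{or} (ii) \emph{holds, and $L$ is trivial.} Apply ($*$). If the $\Pi_x$
lie in a fixed $\PP^n$, then $X=\PP^n$, and $K$ has rank $1$ and degree $-1$.
Otherwise they contain a fixed $Z\simeq\PP^{n-2}$. Let $V'$ be the space of
forms vanishing on $Z$. The map $M\to(V/V')\otimes\OO$ has kernel $K$ and is onto
outside $Z$, so (i) holds.

\emph{Step 2. The case where $L$ is trivial.} Let $\mathbf G$ be the
Grassmannian of subspaces $U\subset V$ of dimension $n-1$. The map
$\bigwedge^{n-1}\varphi$ is a section of the pull-back of $\OO_{\mathbf G}(1)$ to
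$\{(x,U):U\subset M_x\}$. This variety maps onto $\mathbf G$ with connected
fibres, so the section comes from some $\eta\in\bigwedge^{n-1}V^*$. Then
$x\wedge\eta$ is the Pl\"ucker vector of $\Pi_x$. For general $x,y$, the nonzero
vector $x\wedge y\wedge\eta$ represents a $\PP^n$ containing both $\Pi_x$ and
$\Pi_y$. So Step 1 applies.

\emph{Step 3. If $L$ is not trivial, then $\Pi_x\subset X$.} First let $n=2$. By
hypothesis, a general hyperplane contains none of the lines $\Pi_x$. So the dual
$(N-2)$-planes sweep out a proper subvariety $Y\subset\PP(V)$. Suppose that the
lines form a family of dimension $2$. Then $Y$ is a hypersurface, and infinitely
many of these planes pass through its general point. They lie in the tangent
hyperplane, so $Y$ is a hyperplane. Thus the lines have a common point,
contrary to Step 1. Hence the general fibre of $x\mapsto\Pi_x$ has positive
dimension. As this fibre lies in $\Pi_x$, we get $\Pi_x\subset X$.

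For $n\ge3$, take a general surface section $S=X_{U'}$. Wedging with
$\bigwedge^{n-2}\varphi(U')$ gives a map $M_S\to L_S$ which satisfies the
hypothesis, and $L_S$ is not trivial by the Lefschetz theorem. Its lines are the
$\Pi_x\cap\{U'=0\}$. So the general line of $\Pi_x$ through $x$ lies in $X$.

\emph{Step 4.} Let $L$ be nontrivial. The $\Pi_x$ are then divisors on the
smooth variety $X$. If two general ones met, they would do so in dimension
$n-2$, contrary to Step 1. So they are disjoint, and for numerical reasons so
are any two members of the closure of their family. This closure is a curve; let
$B$ be its normalization. The universal $\PP^{n-1}$-bundle over $B$ is finite and
birational over $X$, hence isomorphic to $X$. Now $K$ is the kernel of
$M\to\Omega^1_{X/B}(1)$, and (iii) holds.
\end{proof}

When $n=2$, the hypothesis holds for any nonzero morphism from $M$ to a line
bundle of degree $0$, and case (ii) is contained in case (i).

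\section{Destabilizing subsheaves of higher rank}

The next proposition is used in the proofs of both theorems.

\begin{prop}\label{higher}
Let $E$ be a stable reflexive sheaf of rank $r$, and put $\nu=\mx(E_D)$. Suppose
that $E_D$ has a stable subsheaf of slope $\nu$ and rank $f<r$, where
$2\le f\le n-3$. Put $k=n-f-1$, and assume that for $1\le j<k$:
\begin{itemize}
\item[(a)] stable sheaves of rank $f$ on $X_j$ stay stable on $X_{j+1}$;
\item[(b)] if $G$ is stable on $X_j$, with $\rk G\le r-jf$ and $\mu(G)\le\nu$,
then $\mx(G_{X_{j+1}})\le\nu$.
\end{itemize}
Then $r\ge fk$. If equality holds, $E_{X_k}$ is a direct sum of $k$ stable sheaves
of rank $f$, and some summand $F$ occurs at least twice and has $\sEnd F$ not
inert.
\end{prop}

\begin{proof}
Suppose that $r\le fk$. Let $S_j\subset E_{X_j}$ be the sum of all stable
subsheaves of rank $f$ and slope $\nu$. When $\mx(E_{X_j})=\nu$, it is saturated
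and is a direct sum of, say, $s_j$ stable reflexive sheaves of rank $f$.

\emph{Step 1.} Suppose that $j<k$, that $\mx(E_{X_j})=\nu$, that $s_j\ge j$ and
that $S_j\ne E_{X_j}$. Apply (a) to $S_j$, and (b) to the stable factors of the
quotient. We get $\mx(E_{X_{j+1}})=\nu$ and $S_j|_{X_{j+1}}\subset S_{j+1}$.
Since $\nu\ge\mu(E)$, the sheaf $S_j$ does not descend to $X$. By Lemma
\ref{descent}, as $X_j\supset X_{j+1}$ varies, we obtain infinitely many direct
summands $S_j|_{X_{j+1}}$ of $S_{j+1}$. Hence $s_{j+1}>s_j$.

Call a polystable sheaf isotypic if its stable summands are all isomorphic. If
$S_j$ is isotypic and $s_{j+1}=s_j+1$, then $S_{j+1}$ is isotypic. Indeed,
otherwise it would contain at most two isotypic summands of length $s_j$.

Since $s_1\ge1$ and $r\le fk$, there is a first $m\le k$ with $S_m=E_{X_m}$. We
have $s_m\ge m$. If $s_m=m$, then $s_j=j$ for all $j\le m$, and $E_{X_m}$ is
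isotypic.

\emph{Step 2.} The sheaf $E_{X_m}$ is decomposable and $E$ is simple. So
$\sEnd(E_{X_m})$ is not inert, by Proposition \ref{lift}(ii). If $m=k$, then
$r=fk$ and $E_{X_k}$ is isotypic, and we are done.

Let $m<k$. There are stable summands $F',F''$ of $E_{X_m}$ such that
$\sHom(F',F'')$ is not inert. They stay stable on $X_{m+1}$. By Proposition
\ref{lift}(i) they are not isomorphic, but they have isomorphic restrictions $F$
to $X_{m+1}$. This isomorphism does not lift, so $\sEnd F$ is not inert, by
Proposition \ref{lift}(ii).

If $m+1<k$, then $F$ would stay stable on $X_{m+2}$, and $\sEnd F$ would be inert
by Proposition \ref{lift}(i). Hence $m=k-1$. As $E_{X_m}$ is not isotypic,
$s_m\ge m+1=k$. So $r=fk$, and $F$ is the required summand.
\end{proof}

To deal with the case of equality we need two computations.

\begin{lema}\label{endinert}
The sheaf $\sEnd F$ is inert if $F$ is a null-correlation bundle on $\PP^n$, or
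if $F=\Omega^1_{X/B}(1)$ on a scroll of dimension $3$.
\end{lema}

\begin{proof}
Let $F=\NN$. Only $\Soc_{-1}$ has to be considered. The sequences
\begin{gather*}
0\lra\NN(-2)\lra M\otimes\NN(-1)\lra\sEnd(\NN)(-1)\lra0,\\
0\lra M\otimes\NN(-1)\lra V\otimes\NN(-1)\lra\NN\lra0
\end{gather*}
give $H^1(\sEnd(\NN)(-1))\simeq V$, an irreducible representation of the
symplectic group. If the socle were nonzero it would be the whole space, and
then $h^0(\sEnd\NN_D)=n+2$.

Now $h^0(\NN_D)=h^1(\NN_D(-1))=1$, so $\dim\Hom(M_D,\NN_D)\le n+1$ by
\eqref{euler}. Let $s$ span $H^0(\NN_D)$; then $\NN_D/s\OO=M_D/\OO(-1)$. The
endomorphisms killing $s$ form a hyperplane in $H^0(\sEnd\NN_D)$. They correspond
to the maps $M_D\to\NN_D$ which kill $\OO(-1)$. The map $M_D\to\OO\to\NN_D$ given
by a general point of $D$ and by $s$ is not among these. Hence
$h^0(\sEnd\NN_D)\le n+1$, and the socle is zero.

In the second case $D$ is a surface scroll over $B$, and we have
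$$0\lra\OO_D\lra F_D\lra\Omega^1_{D/B}(1)\lra0 .$$
The two line bundles have degree $0$ and are not isomorphic. The extension does
not split, since $H^0(F_D^*)=0$ by \eqref{releuler} and Kodaira vanishing. So
$F_D$ is simple, and Proposition \ref{lift}(i) applies.
\end{proof}

\section{Proof of Theorem \ref{T1}}

We argue by induction on $n$. Suppose that $E_D$ is not stable. It is
semistable by Theorem \ref{maruyama}. The list of exceptions is closed under
duality. So, replacing $E$ by $E^*$ if necessary, we may assume that $E_D$ has a
stable reflexive subsheaf of slope $\mu(E)$ and rank $f\le r/2$.

\subsection{The case $f\ge2$}

Here $n\ge5$ and $f\le n-3$. Hypothesis (a) of Proposition \ref{higher} holds by
induction, because $f\le\dim X_j-2$ for $j<k$. Hypothesis (b) holds by Theorem
\ref{maruyama}. Thus
$$n-1\ge r\ge f(n-f-1)\ge2n-6 .$$
It follows that $n=5$, $r=4$ and $f=k=2$. Moreover $E_{X_2}=F^{\oplus2}$, with
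$F$ stable and $\sEnd F$ not inert. By Proposition \ref{lift}(i), $F_{X_3}$ is not
stable. By induction and Lemma \ref{endinert}, $X_2$ is a quadric threefold and
$F$ is a twisted spinor bundle. So $X$ is a quadric, and Lemma \ref{quadric}
gives case (iii).

\subsection{The case $f=1$}

We first bring the destabilizing line bundle to $X$.

\begin{lema}\label{linebundle}
Either $E$ is a twisted spinor bundle on a quadric threefold, or there is
$L\in\Pic X$ with $\mu(L)=\mu(E)$ and $\Hom(L_D,E_D)\ne0$ for general $D$.
\end{lema}

\begin{proof}
We begin by showing that, apart from the spinor case, a destabilizing line
bundle on $D$ extends to $X$. For $n\ge4$ this is the Lefschetz theorem. Let
$n=3$, so that $r=2$. If the destabilizing line subsheaf of $E_D$ is unique, it
comes from a line bundle on $I$, hence from $X$.

Otherwise $E_D=L'\oplus L''$, with summands of the same degree. As $E$ is simple,
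$\sEnd E_D$ is not inert. So we may assume that $L''\otimes L'^{*}$ is not inert.
By Proposition \ref{classify}, $D$ is a scroll over a curve $B$ and
$L''\otimes L'^{*}=\Omega^1_{D/B}(1)$. In particular $\omega_X(2)$ is not nef. A
smooth threefold with this property is $\PP^3$, a quadric or a scroll
\cite[\S7.2]{BS}. For $\PP^3$ and for scrolls, $\Pic X\to\Pic D$ is onto. For the
quadric, $L''\otimes L'^*=\OO(\pm1,\mp1)$ and $L'\otimes L''$ comes from $X$. So
$E_D$ is a twist of $\OO(-1,0)\oplus\OO(0,-1)$, and Lemma \ref{quadric} applies.

It remains to make $L$ independent of $D$. The pairs $(L,[\ell])$ for which $L$
has slope $\mu(E)$ and maps nontrivially to $E$ on $\{\ell=0\}$ form a countable
union of constructible subsets of $\Pic X\times\PP(V)$. Choose an irreducible
variety $Z$ of such pairs which is dominant and generically finite over
$\PP(V)$. Consider its general points over a general pencil, with base $X_2$.

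The sheaf $E_{X_2}$ is semistable, by Theorem \ref{maruyama} applied to the
Jordan--H\"older factors of $E_D$, and each $L_{X_2}$ is one of its factors. Since
$\Pic X\to\Pic X_2$ has countable kernel, $L$ is locally constant over the
pencil. As the pencil is general, $L$ is constant on $Z$.
\end{proof}

After a twist we may now assume that $\deg E=0$ and $H^0(E_D)\neq0$. Note that
$H^0(E)=0$. Put $h_j=h^0(E_{X_j})$.

We claim that $E_{X_j}$ is semistable and $h_j\ge j$, for $1\le j\le n-1$. Assume
this for some $j\le n-2$. The sections generate a trivial subsheaf of rank
$h_j$. Outside codimension two, the quotient is semistable of degree $0$ and of
rank less than $n-j$. By Theorem \ref{maruyama}, $E_{X_{j+1}}$ is semistable. If
$h_{j+1}=h_j$, Proposition \ref{lift} would lift the sections to $E$. So
$h_{j+1}>h_j$, and the claim follows.

Since $h_{n-1}\le r\le n-1$, we conclude that
\begin{equation}\label{chain}
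r=n-1,\qquad h_j=j\ \text{ for all } j,\qquad E_C\text{ is trivial}.
\end{equation}

\begin{lema}
There is a nonzero morphism $\varphi:M\to E$.
\end{lema}

\begin{proof}
For $n\ge4$ this follows from \eqref{chain} and Proposition \ref{linear}. Let
$n=3$. The section of $E_D$ gives a sequence
$$0\lra\OO_D\lra E_D\lra\II_Z\otimes L\lra0,$$
with $Z$ finite and $\deg L=0$. This section does not lift to $X$, so $E_D$ is not
inert. As $\OO_D$ is inert, we obtain a nonzero map $M_D\to\II_Z\otimes L$.

Apply Proposition \ref{classify}. In the first alternative $L$ is trivial, and
the image is $\OO_D$ or the ideal of a point, so $Z$ has length at most $1$. In
the other $D$ is a scroll, $L(-1)=\Omega^1_{D/B}$ and $Z=\emptyset$. In both cases
$h^1(\II_Z\otimes L(-1))\le1$, hence $h^1(E_D(-1))\le1$. Since $E_C$ is trivial,
$H^1(E_D(t))$ injects into $H^1(E_D(t+1))$ for $t\le-2$. Writing $A=H^1_*(E)$, we
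get
$$\dim A_t\le\dim A_{t-1}+1\qquad\text{for }t\le-1 .$$

We have $A_{-1}\ne0$, because $H^0(E_D)$ is the kernel of $\ell$ on $A_{-1}$. Let
$t$ be the least degree with $A_t\ne0$, and suppose that $t\le-2$. Then
$\dim A_{t+1}\le2$, so a generator of $A_t$ is killed by a subspace of $V$ of
codimension at most $2$. The base locus of this subspace lies in a line, which
contradicts Lemma \ref{koszul}. Hence $t=-1$ and $\dim A_{-1}=1$. This space is
killed by the general linear form, so $\Soc_{-1}(E)\ne0$.
\end{proof}

Let $J$ be the saturation of the image of $\varphi$, and let $C=X_U$. As $U$ is
general of dimension $n-1\ge\rk J$, the sections $\varphi(U)$ generically
generate $J_C$. So $\deg J\ge0$, and $J=E$ by stability. Then
$U\otimes\OO\to E_C$ is an isomorphism, and Proposition \ref{classify} applies.

Its first case is excluded by stability, and its third gives the scrolls. In
the second case $\OO(-1)\to M$ is given by a skew form. A vector in the kernel of
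this form would give a nonzero map $E\to\OO$. So the form is nondegenerate, and
$E$ is a null-correlation bundle. This proves the first assertion of Theorem
\ref{T1}.

\subsection{The converse}

The bundles $\NN$ and $\Omega^1_{X/B}(1)$ have degree $0$ and are quotients of
$M$, so they acquire a section on $D$. The spinor bundles split on $D$. It
remains to see that the semistable bundle $\Omega^1_{X/B}(1)$ is stable.

If not, it maps nontrivially to a stable reflexive sheaf $G$ of degree $0$ and
rank at most $n-2$. Then $G_D$ has a section, and $G_D$ is stable by what we have
proved. So $G_D$ is trivial of rank one, and $G=\OO_X$. But $H^0(T_{X/B}(-1))=0$
by \eqref{releuler}. This completes the proof of Theorem \ref{T1}. \qed

\section{Proof of Theorem \ref{T2}}

In this section $X=\PP^n$, and $D$ is a general hyperplane.

\subsection{Destabilizing line bundles}

\begin{prop}\label{sections}
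Let $E$ be stable and reflexive of rank $2\le r\le2n-6$. If $\mx(E_D)=0$ and
$H^0(E_D)\ne0$, then $\Hom(M,E)\ne0$.
\end{prop}

\begin{proof}
We have $\mu(E)\le0$ and $H^0(E)=0$, so $E_D$ is not inert. Proposition
\ref{rank} gives $r\ge n-1$, whence $n\ge5$. By Corollary \ref{kernel}, $E_D$
contains a subsheaf $J$ equal to $M_D$ or to $M_D/\OO(-1)$.

\emph{Step 1: $\mx(E_{X_2})\le0$.} The sheaf $R=E_D/J$ has rank at most $n-4$,
and its subsheaves have degree at most $-\deg J$. Let $Y$ be $X_2$ or $X_3$. The
same bound on degrees holds in $R_Y$. Indeed, the torsion of $R$ keeps its
degree, and Theorem \ref{maruyama} applies to the Harder--Narasimhan factors of
$R$ modulo torsion. Also $M_D|_Y=\OO^{\oplus i}\oplus M_Y$, where $i$ is the
codimension of $Y$ in $D$. A subsheaf of this bundle of nonnegative degree has
degree $0$ and lies in $\OO^{\oplus i}$.

Let $J=M_D/\OO(-1)$, which has degree $0$. The skew form defining $\OO(-1)\to M_D$
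is nonzero on $Y$, so $\OO(-1)$ does not lie in $\OO^{\oplus i}$. Taking preimages
in $M_D|_Y$, we see that the subsheaves of $J_Y$ have degree at most $0$. Hence
so do those of $E_Y$.

Let $J=M_D$. Then all subsheaves of $E_Y$ have degree at most $1$. So the
intersection of two saturated subsheaves of degree $1$ again has degree $1$. If
$E_{X_2}$ has a subsheaf of degree $1$, it therefore has a unique minimal
saturated one, $F$, and $F$ is stable. The intersection $F\cap J_{X_2}$ has degree
$0$, so it lies in $\OO$. Thus $\rk F\le1+r-(n-1)\le n-4$.

By Theorem \ref{maruyama}, $F_{X_3}$ is semistable, and it is stable since its
degree is $1$. So it is the minimal subsheaf of degree $1$ of $E_{X_3}$. By Lemma
\ref{descent}, applied on $D$, the sheaf $F$ descends to $E_D$. This contradicts
$\mx(E_D)=0$.

\emph{Step 2: $h^0(E_{X_2})\le h^0(E_D)+1$.} Suppose not. Then a general linear
form has a kernel of dimension at least $2$ on $H^1(E_D(-1))$. Apply Lemma
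\ref{socle}(ii) to $A=H^1_*(E_D)$, for which $\bar A\subset H^1_*(E_{X_2})$. A
hyperplane in the space of linear forms on $X_2$ has dimension $n-2\ge3$, and its
base locus is a point. So the first hypothesis of that lemma holds, by Step 1
and Lemma \ref{koszul}. It follows that $\dim\Soc_{-1}(E_{X_2})\ge2$. Proposition
\ref{rank} on $X_2=\PP^{n-2}$ now gives
$$r\ge h^0(E_{X_2})+2(n-4)+1\ge2n-4,$$
a contradiction.

Finally, $E_{X_2}$ is not trivial, since otherwise its sections would lift to
$E$. We conclude by Proposition \ref{linear}.
\end{proof}

\subsection{The induction}

\begin{prop}\label{induction}
Let $E$ be a stable reflexive sheaf on $\PP^n$ of rank $r\le2n-6$.
\begin{itemize}
\item[(i)] Let $F\subset E_D$ be a saturated stable subsheaf of slope
$\mx(E_D)$, with $\rk F<r$ and $\rk F\le n-3$. Then $F=\OO(a)$ for some $a$, and
$\Hom(M(a),E)\ne0$.
\item[(ii)] Let $\nu\ge\mu(E)$ be a rational number with denominator at most
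$n-2$. Then $\mx(E_D)\le\nu$.
\end{itemize}
\end{prop}

\begin{proof}
We use induction on $n$; there is nothing to prove for $n\le3$.

(i) If $F$ has rank one, this is Proposition \ref{sections}. Suppose that
$f=\rk F\ge2$. We check the hypotheses of Proposition \ref{higher}. For $j<k$ we
have $f\le\dim X_j-2$, so (a) follows from Theorem \ref{T1}. Also
$r-jf\le2\dim X_j-6$, and the denominator of $\mu(F)$ divides $f$. So (b) follows
from part (ii) in lower dimension. Thus
$$2n-6\ge r\ge f(n-f-1)\ge2n-6 .$$
Equality holds, and we obtain a stable sheaf $F'$ of rank $f$ on $\PP^{f+1}$ with
$\sEnd F'$ not inert. By Proposition \ref{lift}(i) and Theorem \ref{T1}, $F'$ is a
twisted null-correlation bundle. This contradicts Lemma \ref{endinert}.

(ii) Let $F\subset E_D$ be saturated and stable of maximal slope. We may assume
that $F\ne E_D$. If $\rk F\le n-3$, then $F=\OO(a)$ by (i), and
$a-1/n\le\mu(E)\le\nu$. The bound on the denominator of $\nu$ gives $a\le\nu$.

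If $\rk F\ge n-2$, then $E_D/F$ has a stable quotient of slope $\mu_{\min}(E_D)$
and rank at most $n-4$. Apply (i) to $E^*$. We find that $b=\mu_{\min}(E_D)$ is an
integer and that $b\le\mu(E)\le b+1/n$. As $r<2n$, the degree $e$ of $E(-b)$ is
$0$ or $1$, and $\deg F(-b)\le e$. If $e=0$, then $\mu(F)\le b\le\nu$. If $e=1$,
then $\nu>b$, so $\nu\ge b+1/(n-2)\ge\mu(F)$.
\end{proof}

\subsection{End of the proof}

If condition (ii) of Theorem \ref{T2} holds, then $E'_D$ has a section and has
slope $\le0$. So it is not stable.

Conversely, suppose that $E_D$ is not stable. It has a stable subsheaf of maximal
slope and a stable quotient of minimal slope whose ranks add up to at most $r$.
One of the two has rank at most $n-3$. By Proposition \ref{induction}(i), some
twist $E'$ of $E$ or $E^*$ has $\mx(E'_D)=0$ and $\Hom(M,E')\ne0$. Hence
$-1/n\le\mu(E')\le0$. As $r<2n$, this means that $c_1(E')\in\{0,-1\}$. \qed

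\subsection{Proof of Corollary \ref{C3}}

We have $n\le2n-6$, so Theorem \ref{T2} applies, and the sheaves listed satisfy
its condition (ii). Conversely, let $\varphi:M\to E'$ be as in that condition. It
does not extend to $V\otimes\OO$, since $H^0(E')=0$. By stability $E'$ has no
subsheaf of rank $n-1$ and degree $0$. So $\varphi$ is injective, by Corollary
\ref{kernel}. If $c_1(E')=-1$, it is an isomorphism.

If $c_1(E')=0$, then $\det\varphi$ defines a hyperplane $H_0$. The cokernel has
length one at the generic point of $H_0$, and depth at least
$\min(2,\dim\OO_y-1)$ at every point $y$. So it is a reflexive sheaf of rank one
on $H_0$, that is, $\OO_{H_0}(-c)$. Finally $c\ge1$, because $H^0(E')=H^1(M)=0$.
\qed

\section{Examples beyond the range}\label{examples}

\begin{exe}[rank $2n-5$ for $n=5$]
Let $\NN$ be a null-correlation bundle on $\PP^5$, and let
$E=(\bigwedge^2\NN)/\OO$. This bundle is self-dual of rank $5$. It is an
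irreducible homogeneous bundle for $\mathrm{Sp}(6)$, hence stable \cite{Um}.
Wedging with the section of $\NN_D$ gives a nonzero map $\NN_D\to E_D$ of rank at
most $3$. As $\NN_D$ is semistable, $E_D$ is not stable.

However, $\Hom(M,E)=0$. A nonzero map would be injective, by Corollary
\ref{kernel} and stability, and would give $h^0(E_{X_2})\ge2$. But
$\NN_{X_2}=\NN'\oplus\OO^{\oplus2}$, with $\NN'$ a null-correlation bundle on
$\PP^3$. So $E_{X_2}=\NN'^{\oplus2}\oplus\OO$ has only one section.
\end{exe}

\begin{exe}[rank $2n-3$ for all $n\ge4$]
Let $F$ be the cokernel of the map $\OO(-1)\to\OO^{\oplus3}$ on $\PP^n$ given by
three independent linear forms. It is stable and reflexive of slope $1/2$, and
$\dim\Ext^1(F,\OO)=n-2$. Consider the universal extension
$$0\lra\OO\lra E\lra F^{\oplus(n-2)}\lra0,$$
which has rank $2n-3$ and $c_1=n-2$.

This sheaf is stable. Indeed, let $G$ be a proper saturated subsheaf of degree
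$e>0$. Its image in $F^{\oplus(n-2)}$ has rank at least $2e$. The extension does
not split over any summand, so $\rk G\ge2e+1$. Then $e<n-2$, and
$\mu(G)\le e/(2e+1)<\mu(E)$.

On a general hyperplane $\dim\Ext^1(F_D,\OO_D)=n-3$. So $F_D$ embeds in $E_D$,
which is therefore not even semistable. Condition (ii) of Theorem \ref{T2} fails,
because $n-2\not\equiv0,\pm1\pmod{2n-3}$.
\end{exe}

\end{document}
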